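\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Irrationality of $\Li_2(1/n)$]{Angelesco systems modulo a prime and the irrationality of $\Li_2(1/n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $1$, $\Li_1(1/n)$, $\Li_2(1/n)$ are linearly independent over $\Q$ for every integer $n$ with $|n|\ge2$, with a polynomial measure of linear independence. In particular, $\Li_2(1/2)=\pi^2/12-(\log 2)^2/2$ is irrational. For $|n|\ge100$ the value $\Li_3(1/n)$ can be added to the list. The proof rests on a single moment determinant. We bound it using the Andreief identity, and we show that it is non-zero by factoring it, modulo a prime, like the determinant of an Angelesco system.
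\end{abstract}
\maketitle

\section{Introduction}

Given a positive integer $s$, the polylogarithm of order $s$ is defined for $|z|<1$ by
\begin{equation}
\Li_s(z)=\sum_{m=1}^\infty\frac{z^m}{m^s}.
\end{equation}
If $s=1$ then this is $-\log(1-z)$, which is transcendental at every rational $z\neq0$. For $s\ge2$ even irrationality is known only at special points. The most studied of these are the reciprocals $z=1/n$ of integers.

These values are a classical testing ground for Hermite--Pad\'e approximation. The work of Maier~\cite{Maier}, Nikishin~\cite{Nik} and Chudnovsky~\cite{Chu} gives irrationality and linear independence when $|n|$ is large. For the dilogarithm, Hata~\cite{Hata93} proved that $\Li_2(1/n)$ is irrational for $n\ge7$ and for $n\le-5$, and Rhin and Viola~\cite{RV05} added $n=6$. Linear independence together with the logarithm was obtained in~\cite{Hata90,VZ,RV19}, within the same range of $n$. For the trilogarithm, the thresholds that we know of, starting with~\cite{Hata90}, require $|n|$ to be at least several hundred.

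Since $\Li_2(1)=\pi^2/6$ and $\Li_2(-1)=-\pi^2/12$, this leaves the seven integers
\begin{equation}\label{eq:seven}
n\in\{-4,-3,-2,2,3,4,5\}.
\end{equation}
To the best of our knowledge, the irrationality of $\Li_2(1/n)$ has remained open for each of them. Our main result settles all seven cases.

\begin{thm}\label{thm:main}
Let $n$ be an integer, and suppose that either
\begin{enumerate}
\item[(i)] $s=2$ and $|n|\ge2$, or
\item[(ii)] $s=3$ and $|n|\ge100$.
\end{enumerate}
Then $1,\Li_1(1/n),\dots,\Li_s(1/n)$ are linearly independent over $\Q$. Moreover, there is a constant $\kappa=\kappa(n)$ such that
\begin{equation}\label{eq:measure}
\big|a_0+a_1\Li_1(1/n)+\dots+a_s\Li_s(1/n)\big|\ge H^{-\kappa}
\end{equation}
for all integers $a_0,\dots,a_s$, not all zero, where $H=\max\{2,|a_0|,\dots,|a_s|\}$.
\end{thm}

\begin{cor}
For every non-zero integer $n$, the number $\Li_2(1/n)$ is irrational. The numbers $1$, $\log2$ and $\pi^2-6(\log2)^2$ are linearly independent over $\Q$.
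\end{cor}

Instead of constructing one small linear form, we estimate a large determinant of linear forms. A determinantal irrationality criterion of this kind was given by Zudilin~\cite{Zud}. Our determinant is a Hankel determinant for a summation functional applied to rational functions with many simple poles. We take this shape from Fauzan's recent proof that $\zeta(5)$ is irrational~\cite{Fau}, whose method has since been applied to other zeta values in~\cite{Lai,FLSZ}. Viewing the tail of a series as a function of the truncation index goes back to Pr\'evost~\cite{Pre}. We are not aware of an application of these ideas to the values~\eqref{eq:seven}.

Our functional is not positive, so neither the size nor the non-vanishing of its determinant is evident. Our proof of non-vanishing is analogous to the argument by which Kozhan and Vaktn\"as~\cite{KV} proved normality for Angelesco systems on the unit circle. They apply the Andreief identity to one block of rows at a time. The measures of different blocks have disjoint supports, so the Vandermonde factor that couples the blocks has constant phase and no cancellation occurs. Here the counterparts of disjoint arcs are distinct residue classes modulo a prime $p$. The coupling factor is then a $p$-adic unit, and non-vanishing reduces to one determinant of size $s+1$. Over $\C$, the block expansion shows that each integer can carry at most $s$ of the integration variables. A similar restriction at the primes dividing $n$ produces a power of $n$ that divides the determinant. Without this power our estimates would not reach $n=2$.

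The paper is arranged as follows. Section~\ref{s:moment} introduces the functional and its moment matrix. Section~\ref{s:tools} contains the block Andreief identity and an inequality for the Vandermonde determinant. In Section~\ref{s:angelesco} we prove non-vanishing. In Section~\ref{s:den} we bound the denominator of the determinant, and in Section~\ref{s:size} its absolute value. Theorem~\ref{thm:main} is proved in Section~\ref{s:indep}. The only outside result from number theory that the proof needs is the prime number theorem.

\section{Linear Forms and Moment Matrices}\label{s:moment}

We fix $s\ge1$ and an integer $n$ with $|n|\ge2$, and we put $z=1/n$. Let $a_0,\dots,a_s$ be integers with $a_s\neq0$, let $H$ be as in Theorem~\ref{thm:main}, and let
\[
\Lambda=a_0+a_1\Li_1(z)+\dots+a_s\Li_s(z).
\]
We stress that all constants and all $o(\cdot)$ and $O(\cdot)$ terms below are independent of $a_0,\dots,a_s$. Define
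\[
\rho(t)=\sum_{i=1}^s\frac{a_i}{t^i},\qquad
\cD=\sum_{i=1}^s a_i\frac{(-1)^{i-1}}{(i-1)!}\,\frac{d^{\,i-1}}{dt^{\,i-1}},
\]
so that $\cD\frac1{t+j}=\rho(t+j)$. For a polynomial $P$ write $S(P)=\sum_{m\ge1}z^mP(m)$.

\begin{defn}
On the space of rational functions whose poles are simple and lie in $\{0,-1,-2,\dots\}$, let $L$ be the linear functional given by $L(P)=S(\cD P)$ for polynomials $P$, and by
\begin{equation}\label{eq:Fj}
L\Big(\frac1{t+j}\Big)=F_j:=-n^ja_0-\sum_{m=1}^jn^{j-m}\rho(m),\qquad j\ge0.
\end{equation}
\end{defn}

Since $\sum_{m\ge1}z^m\rho(m+j)=F_j+n^j\Lambda$, every $R$ in this space satisfies
\begin{equation}\label{eq:Lseries}
L(R)=\sum_{m=1}^\infty z^m(\cD R)(m)-\Lambda\sum_{j\ge0}n^j\Res_{t=-j}R(t).
\end{equation}
Let $f_k(t)=\binom{-t}{k}$. The object of our study is the $N\times N$ matrix
\begin{equation}
M=\Big(L\Big(\frac{f_k(t)}{t+j}\Big)\Big)_{0\le j,k<N},\qquad \Delta_N=\det M.
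\end{equation}
Because $f_k(-j)=\binom jk$, its entries are
\begin{equation}\label{eq:entry}
M_{jk}=\binom jkF_j+S(\cD P_{jk}),\qquad P_{jk}(t)=\frac{f_k(t)-f_k(-j)}{t+j}.
\end{equation}
We write $d=\operatorname{lcm}(1,\dots,N)$. A polynomial is called integer-valued if it maps $\Z$ to $\Z$.

\begin{lem}\label{lem:int}
\begin{enumerate}
\item[(i)] If $P$ is integer-valued of degree $e$, then $(n-1)^{e+1}S(P)\in\Z$.
\item[(ii)] If $0\le j,k<N$, then $d^sF_j\in\Z$ and $d^s\cD P_{jk}$ is integer-valued.
\end{enumerate}
In particular, $\Delta_N$ is a rational number.
\end{lem}
\begin{proof}
(i) Expand $P$ in the basis $\binom{t-1}{i}$, $i\le e$. The coefficients are integers, and $S\big(\binom{t-1}i\big)=(n-1)^{-i-1}$.

(ii) The claim about $F_j$ is clear from~\eqref{eq:Fj}. Next, $f_k(t)=\sum_{i\le k}b_i\binom{t+j}i$ with $b_i\in\Z$. Therefore $P_{jk}=\sum_{1\le i\le k}\frac{b_i}i\binom{t+j-1}{i-1}$, and $dP_{jk}$ is integer-valued. For $1\le i\le N$ we have
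\[
\binom xi=\pm\frac xi\prod_{l=1}^{i-1}\Big(1-\frac xl\Big)\in\Z[x/d].
\]
Hence $P(m+x)\in\Z[x/d]$ whenever $m\in\Z$ and $P$ is integer-valued of degree less than $N$. Thus $d^{\,i}P^{(i)}/i!$ is integer-valued for each $i$. Apply this to $P=dP_{jk}$ and $i\le s-1$.
\end{proof}

\begin{prop}\label{prop:hankel}
With $D(t)=t(t+1)\cdots(t+N-1)$, we have
\[
\Delta_N=\pm\det\big(L(t^{j+k}/D)\big)_{0\le j,k<N}.
\]
\end{prop}
\begin{proof}
The values of the polynomials $D(t)/(t+j)$ at $0,-1,\dots,1-N$ form a diagonal matrix with determinant $\pm(\prod_{k<N}k!)^2$. The Vandermonde determinant of these points is $\pm\prod_{k<N}k!$. So the coefficient matrix of these polynomials has determinant $\pm\prod_{k<N}k!$. The coefficient matrix of the $f_k$ is triangular, with determinant $\pm1/\prod_{k<N}k!$. The two factors cancel.
\end{proof}

\section{Two Determinantal Tools}\label{s:tools}

We write $V_N(\bm t)=\prod_{i<j}(t_j-t_i)$. The first part of the next statement is the result of applying the generalized Andreief identity of~\cite{KV} to each block of rows. We include the short proof.

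\begin{prop}\label{prop:andreief}
Let $\nu_0,\nu_1,\dots$ be complex measures on $\C$ such that every polynomial is integrable with respect to $\sum_m|\nu_m|$.
\begin{enumerate}
\item[(i)] Let $\varphi_j,\psi_j$, $0\le j<N$, be polynomials. Split $\{0,\dots,N-1\}$ into blocks $I_0,I_1,\dots$ of sizes $k_0,k_1,\dots$, and put $m(j)=m$ for $j\in I_m$. Then
\begin{multline}\label{eq:block}
\det\Big(\int\varphi_j\psi_k\,d\nu_{m(j)}\Big)_{j,k}\\
=\frac1{\prod_mk_m!}\int\det\big(\psi_k(t_j)\big)_{j,k}\prod_m\det\big(\varphi_i(t_j)\big)_{i,j\in I_m}\prod_jd\nu_{m(j)}(t_j).
\end{multline}
\item[(ii)] If $\nu=\sum_m\nu_m$, then
\begin{equation}\label{eq:sum}
\det\Big(\int t^{j+k}d\nu\Big)_{0\le j,k<N}=\sum_{k_0+k_1+\dots=N}\frac1{\prod_mk_m!}\int V_N(\bm t)^2\prod_md^{k_m}\nu_m ,
\end{equation}
where in each term $k_m$ of the variables are integrated against $\nu_m$.
\end{enumerate}
\end{prop}
\begin{proof}
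By linearity in each row, the left-hand side of~\eqref{eq:block} is the integral of $\det(\psi_k(t_j))\prod_j\varphi_j(t_j)$. Averaging over the permutations of the variables within each block gives (i). For (ii), apply (i) to $\nu$ with one block and $\varphi_j=\psi_j=t^j$. Then expand the product measure and use the symmetry of $V_N^2$.
\end{proof}

To estimate the integrand in~\eqref{eq:sum}, we use a form of the standard energy inequality of weighted potential theory~\cite{ST}, written in terms of the unit circle. Fix a real $x_*$ and $c>0$. Every $x\in\C$ can be written as
\begin{equation}\label{eq:jouk}
x=x_*+c(\zeta+\zeta^{-1}),\qquad 0<|\zeta|\le1 ,
\end{equation}
and $\zeta$ is unique up to conjugation. Given real numbers $v_0,v_1,\dots$ with $\sum|v_k|<\infty$ and $\sum kv_k^2<\infty$, put
\begin{equation}\label{eq:QE}
Q(x)=\sum_{k\ge0}v_k\re\zeta^k-2\log|\zeta|,\qquad \cE=\log c-v_0+\frac18\sum_{k\ge1}kv_k^2 .
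\end{equation}
The function $Q$ is continuous, and $Q(x)-2\log|x|$ has a finite limit at infinity. Hence $Q$ is uniformly continuous on $\C$.

\begin{lem}\label{lem:energy}
Uniformly in $x_1,\dots,x_N\in\C$, as $N\to\infty$,
\[
\log|V_N(\bm x)|^2\le N\sum_{i=1}^NQ(x_i)+(\cE+o(1))N^2 .
\]
\end{lem}
\begin{proof}
Let $r=1-1/N$. For $|\omega|\le1$ we have
\[
|1-r\omega|^2-r|1-\omega|^2=(1-r)(1-r|\omega|^2)\ge0 .
\]
Moreover, $|x_i-x_j|=c\,|\zeta_i-\zeta_j|\,|1-\zeta_i\zeta_j|/|\zeta_i\zeta_j|$ and $|\zeta_i-\zeta_j|\le|1-\zeta_i\bar\zeta_j|$. Therefore
\[
\log|x_i-x_j|\le\log\frac cr-\log|\zeta_i\zeta_j|+G_{ij},
\]
where
\[
G_{ij}=\log|1-r\zeta_i\bar\zeta_j|+\log|1-r\zeta_i\zeta_j|=-2\sum_{k\ge1}\frac{r^k}k\re\zeta_i^k\,\re\zeta_j^k .
\]
Sum over $i\neq j$, and use $G_{ii}\ge-2\log N$. With $\pi_k=\sum_i\re\zeta_i^k$ we get
\[
\log|V_N(\bm x)|^2\le N^2\log c-2N\sum_i\log|\zeta_i|-2\sum_{k\ge1}\frac{r^k}k\pi_k^2+O(N\log N).
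\]
Completing the square gives $-2\pi_k^2/k\le Nv_k\pi_k+N^2kv_k^2/8$. Finally, replacing $r^kv_k\pi_k$ by $v_k\pi_k$ changes the bound by at most $N^2\sum_k(1-r^k)|v_k|=o(N^2)$.
\end{proof}

\section{An Angelesco System Modulo a Prime}\label{s:angelesco}

For a prime $p$, let $\Z_{(p)}$ be the ring of $p$-integral rational numbers. The operator $\cD$ preserves $\Z_{(p)}[t]$. If $p\nmid n-1$, then $S$ maps $\Z_{(p)}[t]$ to $\Z_{(p)}$ by Lemma~\ref{lem:int}(i).

\begin{thm}\label{thm:nonzero}
There is $p_0=p_0(s,n)$ such that $\Delta_{(s+1)p}\neq0$ for every prime $p>p_0$ that does not divide $a_s$.
\end{thm}
\begin{rem}
We group the rows of $M$ into $p$ blocks according to $j\bmod p$. The proof shows that, modulo $p$, the block $j\equiv\alpha$ of $p^sM$ is carried by the residue class $t\equiv-\alpha$ alone. These classes are disjoint, as the supports of an Angelesco system are. The determinant then splits as the integrand of~\eqref{eq:block} does, into a Vandermonde factor that couples the blocks and one determinant for each block.
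\end{rem}
\begin{proof}
Let $N=(s+1)p$, where $p>s+1$ and $p\nmid n(n-1)$. Then $N<p^2$, so $p^sM$ has entries in $\Z_{(p)}$ by Lemma~\ref{lem:int}. Write
\[
j=\alpha+p\sigma,\qquad k=\beta+p\tau,\qquad 0\le\alpha,\beta<p,\quad 0\le\sigma,\tau\le s .
\]
All congruences below are modulo $p$.

In $p^sF_j$ only the terms $a_s/m^s$ with $p\mid m$ survive. The theorems of Fermat and Lucas give
\begin{equation}\label{eq:first}
p^s\binom jkF_j\equiv-a_sn^\alpha\binom\alpha\beta\binom\sigma\tau h_\sigma,\qquad h_\sigma=\sum_{i=1}^\sigma\frac{n^{\sigma-i}}{i^s}.
\end{equation}

Now consider the second term of~\eqref{eq:entry}. Since $p^\tau f_k\in\Z_{(p)}[t]$, we have $p^sP_{jk}\equiv0$ when $\tau<s$. Let $\tau=s$. The numerator of $f_k$ satisfies
\[
\prod_{i=0}^{k-1}(-t-i)\equiv(t-t^p)^s\,\beta!\,f_\beta(t),
\]
while $k!/p^s\equiv(-1)^ss!\,\beta!$ by Wilson's theorem. So in $\F_p[t]$,
\[
p^sP_{jk}(t)=\frac{(t^p-t)^sf_\beta(t)}{s!\,(t+\alpha)} .
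\]
This polynomial vanishes to order at least $s$ at every point of $\F_p$ other than $-\alpha$. Its expansion at $-\alpha$ begins with $\frac{(-1)^s}{s!}\binom\alpha\beta(t+\alpha)^{s-1}$. The operator $\cD$ has order $s-1$. Hence, for $m\in\Z$,
\begin{equation}\label{eq:support}
p^s\cD P_{jk}(m)\equiv
\begin{cases}
-\dfrac{a_s}{s!}\dbinom\alpha\beta, & m\equiv-\alpha,\\[2mm]
0, & \text{otherwise}.
\end{cases}
\end{equation}
For any $P\in\Z_{(p)}[t]$ we have
\[
(1-z^p)S(P)=\sum_{m=1}^pz^mP(m)+z^pS\big(P(t+p)-P(t)\big)\equiv\sum_{m=1}^pz^mP(m).
\]
We apply this to~\eqref{eq:support}, noting that $z^{p-\alpha}/(1-z^p)\equiv n^\alpha/(n-1)$. Together with~\eqref{eq:first}, this gives
\[
p^sM_{jk}\equiv-a_s\,n^\alpha\binom\alpha\beta B_{\sigma\tau},\qquad
B_{\sigma\tau}=\binom\sigma\tau h_\sigma+\frac{\delta_{\tau,s}}{s!\,(n-1)} .
\]

The right-hand side is a Kronecker product. The determinant of $\big(\binom\alpha\beta\big)$ is the normalized Vandermonde determinant $V_p(0,\dots,p-1)/\prod_{\beta<p}\beta!=1$. Therefore
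\[
p^{sN}\Delta_N\equiv(-a_s)^N\,n^{(s+1)p(p-1)/2}\,(\det B)^p .
\]
The matrix $B$ does not depend on $p$. Since $h_0=0$, only the last entry of its first row is non-zero. By Pascal's rule, the determinant of $\big(\binom\sigma\tau\big)$ over $1\le\sigma\le s$, $0\le\tau<s$ equals $1$. Thus
\[
\det B=\pm\frac{h_1\cdots h_s}{s!\,(n-1)} .
\]
For $\sigma\ge1$ we have $|z^{\sigma-1}h_\sigma-1|\le\sum_{i\ge2}2^{1-i}i^{-s}<1$, so $h_\sigma\neq0$. Hence $\det B$ is a non-zero rational number, and it is a unit modulo every large prime.
\end{proof}

\section{The Denominator of $\Delta_N$}\label{s:den}

\begin{prop}\label{prop:val}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] In all cases, $\ord_p\Delta_N\ge-sN\ord_pd-\frac14N^2\ord_p(n-1)$.
\item[(ii)] If $p\nmid n-1$ and $\sqrt N<p\le N$, then $\ord_p\Delta_N\ge-(s+1)(N-p)$.
\item[(iii)] If $p\mid n$, then $\ord_p\Delta_N\ge-sN\ord_pd+\big(\frac{N^2}{2(s+1)}-N\big)\ord_pn$.
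\end{enumerate}
\end{prop}
\begin{proof}
(i) Replace the $i$-th row of $M$ by $\sum_j(-1)^j\binom ij(\text{row }j)$, for all $i$ simultaneously. This changes at most the sign of the determinant. Since
\[
\sum_j(-1)^j\binom ij\frac1{t+j}=\frac{i!}{t(t+1)\cdots(t+i)},
\]
the polynomial $\sum_j(-1)^j\binom ijP_{jk}$ is the polynomial part of a rational function of degree $k-i-1$. It therefore has degree less than $k-i$, and it is zero if $k\le i$. By Lemma~\ref{lem:int}, the new $(i,k)$ entry becomes an integer after multiplication by $d^s(n-1)^{\max\{k-i,0\}}$. If a permutation $\sigma$ satisfies $\sigma(i)>i$ for exactly $l$ indices, then
\[
\sum_i\max\{\sigma(i)-i,0\}\le l(N-l)\le N^2/4 .
\]
The claim follows from the Leibniz formula.

(ii) Here $\ord_pd=1$, so the entries in each of the $N-p$ rows with $j\ge p$ have order at least $-s$. If $j<p$, then $F_j\in\Z_{(p)}$ and $p^{\lfloor k/p\rfloor}P_{jk}\in\Z_{(p)}[t]$, so $\ord_pM_{jk}\ge-\lfloor k/p\rfloor$. In each term of the Leibniz formula these $p$ rows use distinct columns. Their total order is therefore at least
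\[
-\sum_{k=N-p}^{N-1}\lfloor k/p\rfloor=-(N-p).
\]

(iii) Shifting the summation index shows that every polynomial $P$ satisfies
\[
S(P)=-\sum_{i=0}^{N-1}n^iP(-i)+n^NS\big(P(t-N)\big).
\]
We use this with $P=\cD P_{jk}$. For $i\neq j$ we have
\[
-\cD P_{jk}(-i)=(A_i)_{jk}+\binom jk\rho(j-i),\qquad (A_i)_{jk}:=-\cD\Big(\frac{f_k(t)}{t+j}\Big)\Big|_{t=-i}.
\]
By~\eqref{eq:Fj}, the terms $n^i\binom jk\rho(j-i)$ with $i<j$ cancel against $\binom jkF_j$. So~\eqref{eq:entry} becomes
\begin{equation}\label{eq:nadic}
M=\sum_{i=0}^Nn^iA_i,
\end{equation}
where the remaining entries are $(A_N)_{jk}=S\big((\cD P_{jk})(t-N)\big)$ and
\[
(A_j)_{jk}=\binom jk\Big(-a_0+\sum_{j<i<N}n^{i-j}\rho(j-i)\Big)-\cD P_{jk}(-j).
\]
Since $p\nmid n-1$, Lemma~\ref{lem:int} shows that each $d^sA_i$ has entries in $\Z_{(p)}$.

Let $i<N$. The rows of $A_i$ with $j\neq i$ lie in the span of the $s$ vectors $\big(f_k^{(l)}(-i)\big)_k$, $0\le l<s$. Hence $A_i$ has rank at most $s+1$. Expand the determinant of~\eqref{eq:nadic} by linearity in the rows. A term vanishes if it takes more than $s+1$ rows from the same $A_i$ with $i<N$. In every other term the exponent of $n$ is at least
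\[
\sum_{l=0}^{N-1}\Big\lfloor\frac l{s+1}\Big\rfloor\ge\frac{N^2}{2(s+1)}-N .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:lower}
If $\Delta_N\neq0$, then $\log|\Delta_N|\ge-(A+o(1))N^2$, where
\begin{equation}\label{eq:A}
A=\frac{s(s+2)}{2(s+1)}-\frac{\log|n|}{2(s+1)}+\frac{\log|n-1|}4 .
\end{equation}
\end{thm}
\begin{proof}
We have $\log|\Delta_N|=\sum_p\ord_p\Delta_N\cdot\log p$. For large $N$, all primes dividing $n(n-1)$ are at most $\sqrt N$. Since $\ord_pd\cdot\log p\le\log N$, parts (i) and (iii) of Proposition~\ref{prop:val} show that the primes $p\le\sqrt N$ contribute at least
\[
\Big(\frac{\log|n|}{2(s+1)}-\frac{\log|n-1|}4\Big)N^2-O(N^{3/2}\log N).
\]
The contribution of the primes $p>N$ is non-negative by (i). By (i), (ii) and the prime number theorem, the remaining primes contribute at least
\begin{multline*}
-\sum_{p\le N}\min\{sN,(s+1)(N-p)\}\log p\\
=-N^2\int_0^1\min\{s,(s+1)(1-x)\}\,dx+o(N^2).
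\end{multline*}
The integral equals $s(s+2)/(2(s+1))$.
\end{proof}

\section{The Size of $\Delta_N$}\label{s:size}

We will represent $P\mapsto L(P/D)$ by a complex measure and apply Propositions~\ref{prop:hankel} and~\ref{prop:andreief}. The last term of~\eqref{eq:Lseries} corresponds to
\[
\nu_0=-\Lambda\sum_{j=0}^{N-1}\frac{n^j}{D'(-j)}\,\delta_{-j}.
\]
Since $|D'(-j)|=j!\,(N-1-j)!$, its total variation satisfies
\begin{equation}\label{eq:nu0}
N^N|\nu_0|(\C)=|\Lambda|\,\frac{N^N(1+|n|)^{N-1}}{(N-1)!}\le|\Lambda|\,e^{O(N)}.
\end{equation}
We also need the inequality
\begin{equation}\label{eq:elem}
\log\frac{1+ue^\tau}{1+ue^{-\tau}}\ge\frac{2u\tau}{1+u},\qquad 0<u\le1,\quad\tau\ge0 .
\end{equation}
It holds because both sides vanish at $\tau=0$, and the derivative of the left-hand side is $(2u\cosh\tau+2u^2)/(1+2u\cosh\tau+u^2)$, which is smallest at $\tau=0$.

\subsection{The case of any $n$}

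Choose real parameters $n_0>1$ and $0<w<1$. Put $\lambda=\log n_0$ and
\[
c=\frac w{(1-w)^2},\qquad
\mu_1=c\Big(\log\frac1w-\frac{1-w^2}2\Big),\qquad
\mu_2=c\Big(1-w-\frac{1-w^3}3\Big),
\]
and let
\begin{equation}\label{eq:E}
E=-2c\lambda-(1+2c)\log\frac1w+\frac{1+w}{1-w}+\frac{(c\lambda+\mu_1)^2}2+\frac{\mu_2^2}4+\frac{c^2}{49}.
\end{equation}

\begin{thm}\label{thm:upper1}
Suppose that $|n|\ge n_0$ and
\begin{equation}\label{eq:mass}
c\Big(\lambda+\log\frac1w-1+w\Big)\ge1 .
\end{equation}
Then there is a constant $C>0$ such that $|\Lambda|\le e^{-CN}$ implies
\[
\log|\Delta_N|\le N\log H+\Big(E-\frac1{2s}\log\frac{|n|}{n_0}+o(1)\Big)N^2 .
\]
\end{thm}
\begin{proof}
\emph{Step 1: the external field.} For $x\ge0$ let
\[
U(x)=\lambda x+\int_0^1\log(x+y)\,dy .
\]
We use~\eqref{eq:jouk} with $x_*=2c$. Parametrize $y\in[0,1]$ by $y=c(u+u^{-1}-2)$ with $w\le u\le1$, so that
\[
x+y=\frac cu(1+u\zeta)(1+u/\zeta).
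\]
Define
\[
Q(x)=2c\lambda(1+\re\zeta)+\int_0^1\Big(\log\frac cu+2\log|1+u\zeta|\Big)dy-2\log|\zeta| .
\]
This has the form~\eqref{eq:QE}. Put $\mu_k=\int_0^1u^k\,dy=c\int_w^1(u^{k-2}-u^k)\,du$, which agrees with the above for $k=1,2$. Then
\begin{gather*}
v_0=2c\lambda+\log c+(1+2c)\log\frac1w-\frac{1+w}{1-w},\\
v_1=2(c\lambda+\mu_1),\qquad v_k=\frac{2(-1)^{k+1}\mu_k}k\quad(k\ge2).
\end{gather*}
For $k\ge3$ we use $\mu_k\le2c/(k^2-1)$, which gives
\[
\frac18\sum_{k\ge3}kv_k^2=\sum_{k\ge3}\frac{\mu_k^2}{2k}\le\frac{2c^2}9\sum_{k\ge3}\frac k{(k^2-1)^2}=\frac{13c^2}{648}<\frac{c^2}{49}.
\]
Hence $\cE\le E$.

On $[0,4c]$ we have $|\zeta|=1$ and $U=Q$. For $x>4c$ write $\zeta=e^{-\tau}$ with $\tau>0$. Note that $\int_0^1\frac u{1+u}\,dy=c(\log\frac1w-1+w)$. By~\eqref{eq:elem} and~\eqref{eq:mass},
\begin{align*}
U(x)-Q(x)&=2c\lambda\sinh\tau+\int_0^1\log\frac{1+ue^\tau}{1+ue^{-\tau}}\,dy-2\tau\\
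&\ge2c\lambda(\sinh\tau-\tau).
\end{align*}
So $U-Q$ is non-negative on $[0,\infty)$ and grows at least linearly. With $x_m=(m-1)/N$, it follows that
\begin{equation}\label{eq:sumUQ}
\sum_{m\ge1}e^{-N(U(x_m)-Q(x_m))}=O(N).
\end{equation}

\emph{Step 2: the block expansion.} For $m\ge1$ define a measure on the circle $|t-m|=\frac12$ by
\[
d\nu_m(t)=-\frac{z^m}{2\pi i}\,\frac{\rho(m-t)}{D(t)}\,dt .
\]
By Cauchy's formula, $\int P\,d\nu_m=z^m\cD(P/D)(m)$. So~\eqref{eq:Lseries} gives $L(P/D)=\int P\,d\nu$ with $\nu=\sum_{m\ge0}\nu_m$, and $\pm\Delta_N$ equals the sum~\eqref{eq:sum}.

Let $m\ge1$. Integration of $k_m$ variables against $\nu_m$ involves only derivatives of total order at most $k_m(s-1)$, taken where all these variables equal $m$. There $V_N^2$ vanishes to order $k_m(k_m-1)$. Hence a term of~\eqref{eq:sum} vanishes unless $k_m\le s$ for all $m\ge1$.

In a surviving term, label a variable by $m$ if it is integrated against $\nu_m$ with $m\ge1$, and by $N$ if it is integrated against $\nu_0$. The $l$-th smallest label is at least $l/s$, so the labels add up to at least $N^2/(2s)$. Put $\theta=n_0/|n|\le1$ and
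\[
\widetilde\nu=\theta^{-N}|\nu_0|+\sum_{m\ge1}\theta^{-m}|\nu_m| .
\]
Taking absolute values in~\eqref{eq:sum}, and applying Lemma~\ref{lem:energy} to the points $t_i/N$, we obtain
\begin{equation}\label{eq:mainbound}
\begin{aligned}
|\Delta_N|&\le\theta^{N^2/(2s)}\int|V_N(\bm t)|^2\,d^N\widetilde\nu\\
&\le\theta^{N^2/(2s)}e^{(\cE+o(1))N^2}\Big(N^N\int e^{NQ(t/N)}\,d\widetilde\nu(t)\Big)^N.
\end{aligned}
\end{equation}

\emph{Step 3: the single integral.} On the circle $|t-m|=\frac12$, concavity of the logarithm gives
\[
\log|D(t)|\ge\sum_{j=0}^{N-1}\log\big(m+j-\tfrac12\big)\ge N\log N+N\int_0^1\log(x_m+y)\,dy .
\]
On this circle we also have $\rho(m-t)=O(H)$, and $Q(t/N)=Q(x_m)+o(1)$ uniformly in $m$. Finally, $\theta^{-m}|z|^m=n_0^{-m}\le e^{-N\lambda x_m}$. By~\eqref{eq:sumUQ}, the circles contribute at most $He^{o(N)}$ to the bracket in~\eqref{eq:mainbound}.

The function $Q$ is bounded on $[-1,0]$. By~\eqref{eq:nu0}, the measure $\nu_0$ contributes at most $|\Lambda|e^{CN}\le1$, if $C$ is chosen large enough. Substituting these bounds into~\eqref{eq:mainbound} completes the proof.
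\end{proof}

\subsection{The case of negative $n$}

If $n<0$, the series in~\eqref{eq:Lseries} alternates. We can exploit this by integrating along a vertical line through a half-integer.

\begin{thm}\label{thm:upper2}
Let $n\le-2$. Then there is a constant $C>0$ such that $|\Lambda|\le e^{-CN}$ implies
\[
\log|\Delta_N|\le N\log H+(-1.55+o(1))N^2 .
\]
\end{thm}
\begin{proof}
\emph{Step 1: the external field.} For real $x$ let
\[
U(x)=\pi|x|+\int_0^1\log|y+ix|\,dy .
\]
We now use~\eqref{eq:jouk} with $x_*=0$ and $c=3/8$. Parametrize $y=c(u^{-1}-u)$ with $\frac13\le u\le1$, so that
\[
x^2+y^2=\frac{c^2}{u^2}(1+u^2\zeta^2)(1+u^2\zeta^{-2}).
\]
Define
\begin{multline*}
Q(x)=\frac32+3\sum_{k\ge1}\frac{(-1)^{k+1}\re\zeta^{2k}}{4k^2-1}\\
+\int_0^1\Big(\log\frac cu+\log|1+u^2\zeta^2|\Big)dy-2\log|\zeta| .
\end{multline*}
In the notation~\eqref{eq:QE}, the odd coefficients vanish and $v_0=1+\log\frac98$. For $k\ge1$,
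\[
|v_{2k}|=\frac3{4k^2-1}+\frac ck\int_{1/3}^1(u^{2k}+u^{2k-2})\,du\le\frac{9}{2(4k^2-1)},
\]
and $v_2=37/27$. Since $\sum_{k\ge2}k/(4k^2-1)^2=1/72$, we get
\[
\cE\le-1-\log3+\frac14\Big(\frac{37}{27}\Big)^2+\frac9{128}=-1.5588\ldots<-1.55 .
\]

By the Fourier series of $|\cos\phi|$, we have $U=Q$ on $[-\frac34,\frac34]$. Both functions are even, so let $x>\frac34$ and $\zeta=e^{-\tau}$. The first line in the definition of $Q$ sums to $\frac32(\zeta+\zeta^{-1})\arctan\zeta$. Also $\frac\pi4-\arctan e^{-\tau}=\frac12\arctan(\sinh\tau)$. Therefore
\[
U(x)-Q(x)=\frac32\cosh\tau\,\arctan(\sinh\tau)+\frac12\int_0^1\log\frac{1+u^2e^{2\tau}}{1+u^2e^{-2\tau}}\,dy-2\tau .
\]
Using~\eqref{eq:elem} and $\int_0^1\frac{u^2}{1+u^2}\,dy=\frac14$, we find
\[
U(x)-Q(x)\ge\frac32\big(\cosh\tau\,\arctan(\sinh\tau)-\tau\big).
\]
The right-hand side vanishes at $\tau=0$ and is increasing. So $U-Q$ is non-negative on the real line and grows at least linearly in $|x|$.

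\emph{Step 2: the contour integral.} The function $g(t)=\pi|z|^t/\sin\pi t$ has residue $z^m$ at $t=m$. Closing the contour to the right gives
\[
\sum_{m\ge1}z^m\cD(P/D)(m)=-\frac1{2\pi i}\int_{\frac12-i\infty}^{\frac12+i\infty}\cD(P/D)(t)\,g(t)\,dt .
\]
After integrating by parts, this equals $\int P\,d\nu_1$ for a measure $\nu_1$ on the line $t=\frac12+i\eta$ that satisfies
\[
d|\nu_1|\le O(H)\,\frac{e^{-\pi|\eta|}\,d\eta}{|D(\frac12+i\eta)|}.
\]
For $j\le\sigma\le j+1$ we have $|\sigma+i\eta|\le\frac{2j+2}{2j+1}\,|j+\frac12+i\eta|$. The product of these fractions over $0\le j<N$ is at most $2N$. Hence
\[
\log|D(\tfrac12+i\eta)|\ge N\log N+N\int_0^1\log|y+i\eta/N|\,dy-\log 2N .
\]

Apply~\eqref{eq:sum} to $\nu=\nu_0+\nu_1$, and Lemma~\ref{lem:energy} to the values of $x(t)=(t-\frac12)/(iN)$. This gives
\[
|\Delta_N|\le e^{(\cE+o(1))N^2}\Big(N^N\int e^{NQ(x(t))}\,d(|\nu_0|+|\nu_1|)(t)\Big)^N .
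\]
The measure $\nu_1$ contributes $O(HN^2)\int e^{-N(U(x)-Q(x))}dx=O(HN^2)$ to the bracket. On the support of $\nu_0$ we have $|x(t)|\le1$. By~\eqref{eq:nu0}, this measure contributes at most $|\Lambda|e^{CN}\le1$, if $C$ is chosen large enough.
\end{proof}

\section{Linear Independence of Polylogarithms}\label{s:indep}

Each of Theorems~\ref{thm:upper1} and~\ref{thm:upper2} gives a bound of the form
\begin{equation}\label{eq:Bbound}
\log|\Delta_N|\le N\log H-(B+o(1))N^2\qquad\text{if }|\Lambda|\le e^{-CN}.
\end{equation}
In the first of them $B=-E+\frac1{2s}\log(|n|/n_0)$, and in the second $B=1.55$.

\begin{prop}\label{prop:crit}
Let $A$ be given by~\eqref{eq:A}. If $B>A$ for one of these two values of $B$, then~\eqref{eq:measure} holds for some $\kappa$.
\end{prop}
\begin{proof}
Lowering $s$ decreases $A$ and does not decrease $B$. The case $a_1=\dots=a_s=0$ is trivial. So we may replace $s$ by the largest index with $a_s\neq0$.

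Let $\delta=B-A>0$. By Theorem~\ref{thm:lower} and~\eqref{eq:Bbound}, there is $N_0$ with the following property:
\begin{equation}\label{eq:dichotomy}
\text{if } N\ge N_0,\ \ \Delta_N\neq0,\ \ N>\frac2\delta\log H,\quad\text{then }|\Lambda|>e^{-CN}.
\end{equation}
By the prime number theorem, there is $X_0\ge\max\{N_0,p_0\}$ such that the product of the primes in $(X,2X]$ exceeds $e^{X/2}$ for all $X\ge X_0$. Take
\[
X=\max\{X_0,\,(2+2/\delta)\log H\}.
\]
This product then exceeds $H\ge|a_s|$, so some prime $p\in(X,2X]$ does not divide $a_s$. Let $N=(s+1)p$. Then $\Delta_N\neq0$ by Theorem~\ref{thm:nonzero}, and~\eqref{eq:dichotomy} gives
\[
|\Lambda|>e^{-2C(s+1)X}.
\]
Since $H\ge2$, we have $X=O(\log H)$, and~\eqref{eq:measure} follows.
\end{proof}

It remains to check that $B>A$ in the cases of Theorem~\ref{thm:main}. We use two choices of the parameters in Theorem~\ref{thm:upper1}. The table lists the quantities in~\eqref{eq:E}, rounded, and the left-hand side of~\eqref{eq:mass}.
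\[
\begin{array}{c|c|c|c|c|c|c|c|c}
n_0&w&c&c\lambda&\log\frac1w&\mu_1&\mu_2&\eqref{eq:mass}&E\\ \hline
2&3/8&24/25&0.66542&0.98083&0.52910&0.29688&1.007&-1.2406\\
100&2/15&30/169&0.81749&2.01490&0.27050&0.09481&1.021&-2.4628
\end{array}
\]
In both rows~\eqref{eq:mass} holds. We have $E<-1.24$ in the first row and $E<-2.46$ in the second.

\subsection{The case of the dilogarithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Here $A=\frac43-\frac16\log|n|+\frac14\log|n-1|$. With the first row of the table,
\[
B-A>\phi(n)-0.2667,\qquad \phi(n)=\tfrac5{12}\log|n|-\tfrac14\log|n-1| .
\]
We have $\phi(2)>0.288$, $\phi(3)>0.284$ and $\phi(-7)>0.290$. Moreover, $\phi(n)$ increases with $|n|$ for $n\ge3$ and for $n\le-7$. Hence $B>A$ for all $n\ge2$ and all $n\le-7$.

For $-6\le n\le-2$ we use Theorem~\ref{thm:upper2}. In this range $A$ increases with $|n|$, so
\[
A\le\tfrac43-\tfrac16\log6+\tfrac14\log7<1.522<1.55=B .
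\]
In all cases Proposition~\ref{prop:crit} applies.
\end{proof}

\subsection{The case of the trilogarithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Here $A=\frac{15}8-\frac18\log|n|+\frac14\log|n-1|$. With the second row of the table,
\[
B-A>2.46-\frac{15}8+\frac16\log\frac{|n|}{100}+\frac18\log|n|-\frac14\log(|n|+1).
\]
The right-hand side increases with $|n|$, and it exceeds $0.006$ at $|n|=100$. So Proposition~\ref{prop:crit} applies for all $|n|\ge100$.
\end{proof}

\begin{rem}
We have not optimized the threshold $100$ or the exponent $\kappa$. The estimates above fall well short of $\Li_3(1/2)$, and we do not prove its irrationality.
\end{rem}

\end{document}
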